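\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\St}{\operatorname{St}}
\newcommand{\val}{\operatorname{val}}
\title{Maximal subgroups of ample groups\\ without Property E}
\author{Claude}
\date{Autonomous unpublished manuscript}
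\begin{document}

\maketitle

\begin{abstract}
Grigorchuk and Vorobets determined which stabilizers of closed sets and of
clopen partitions are maximal in a minimal ample (topological full) group,
under an assumption called Property E. We give the classification without
this assumption. It involves one new condition and one new family of
subgroups, and both are needed: every countable nonabelian free group has a
free minimal action on a Cantor set whose full group retracts onto it, and
for this action all four of their classification theorems that assume
Property E fail. The same action yields a counterexample to Matui's AH
conjecture. We also disprove the conjecture of Grigorchuk and Vorobets on
maximal subgroups for Cantor minimal systems.
\end{abstract}

\section{Introduction}

The subject of this paper is the classification of maximal subgroups in
ample groups, also known as topological full groups. We start by recalling
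the setting and the known results.

Let $X$ be a Cantor set and $G$ a group of its homeomorphisms. The
\emph{full amplification} $\F(G)$ consists of the homeomorphisms that agree
near each point with some element of $G$. A group $\cG$ is \emph{ample} if
$\F(\cG)=\cG$. Its elements supported in a clopen set $U$ form the
\emph{local subgroup} $\cG_U$. An ample group that acts minimally resembles
a finite symmetric group, where the most visible maximal subgroups are
stabilizers of subsets and of partitions. Here are their counterparts. All
clopen partitions are understood to have nonempty blocks.

\begin{definition}\label{def-standard}
A subgroup $K$ of a group $\Gamma\subset\cG$ is a \textbf{standard
stabilizer} in $\Gamma$ if it has one of the following forms:
\begin{itemize}
\item[(a)] $K=\St_\Gamma(Y)$, where $Y$ is a nonempty, closed, nowhere dense
set on which $K$ acts minimally;
\item[(b)] $K=\St_\Gamma(\cP)$, where $\cP$ is a partition of $X$ into two
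clopen sets;
\item[(c)] $K=\St_\Gamma(\cP)$, where $\cP$ is a partition of $X$ into three
or more clopen sets that $K$ permutes transitively.
\end{itemize}
\end{definition}

Grigorchuk and Vorobets proved that standard stabilizers in a minimal ample
group $\cG$ are maximal \cite[Theorems 1.2--1.5]{GV}. They also proved that
a maximal subgroup which acts minimally and contains a nontrivial local
subgroup is the stabilizer of a clopen partition \cite[Theorem 1.6]{GV}.
Except for finite sets $Y$, these results assume \emph{Property E}: the group
$\cG_{U_1\cup U_2}$ is generated by $\cG_{U_1}$ and $\cG_{U_2}$ whenever the
clopen sets $U_1$ and $U_2$ intersect. The property is verified in \cite{GV}
for almost finite and for purely infinite actions. Within these two classes,
Matui \cite{M26b} extended the result on nowhere dense sets to all groups
between $[\cG,\cG]$ and $\cG$. To our knowledge, it has been open whether
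Property E holds for every minimal ample group, and whether the theorems
need it.

Our first result assumes nothing beyond minimality. Let $\sS$ and $\sA$ be
the normal subgroups of $\cG$ generated by the generalized $2$-cycles and by
the generalized $3$-cycles, respectively (see Section \ref{sect-perm}). They
were introduced by Nekrashevych \cite{Nek}. Let $\sA_U$ be the group
generated by the generalized $3$-cycles supported in $U$.

\begin{theorem}\label{main1}
Let $\cG$ be an ample group acting minimally on a Cantor set, and let
$\Gamma$ be a group with $\sA\subset\Gamma\subset\cG$. Suppose that a
subgroup $H\subset\Gamma$ either does not act minimally or contains $\sA_U$
for some nonempty clopen set $U$. Then $H$ is maximal in $\Gamma$ if and only
if one of the following holds:
\begin{itemize}
\item[(i)] $H$ is a standard stabilizer in $\Gamma$ and $H\sA=\Gamma$;
\item[(ii)] $H\supset\sA$ and $H/\sA$ is maximal in $\Gamma/\sA$.
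\end{itemize}
If $\Gamma\subset\sS$, then every standard stabilizer in $\Gamma$ is maximal.
\end{theorem}

Under Property E, the equality in (i) is automatic, and for $\Gamma=\cG$ no
subgroup in (ii) contains a nontrivial local subgroup (Remark
\ref{recover}). One would like to prove this in general. The next two
theorems, which are the core of the paper, show that it is false.

\begin{theorem}\label{main2}
Let $\La$ be a countable nonabelian free group. There exist a free minimal
action of $\La$ on a Cantor set and a homomorphism $\phi$ from the ample
group $\cG=\F(\La)$ onto $\La$ that restricts to the identity on $\La$. This
homomorphism is trivial on $\sS$ and on $\cG_U$ for some nonempty clopen set
$U$.
\end{theorem}

In particular, the commutator subgroup of $\cG$ is not simple and differs
from $\sA$. If $\La$ has infinite rank, every countable group is a quotient
of $\cG$.

\begin{theorem}\label{main3}
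The action in Theorem \ref{main2} can be chosen so that the following hold.
\begin{itemize}
\item[(i)] For each of the forms (a), (b), (c), some standard stabilizer of
that form is not maximal in $\cG$. In case (a) the set $Y$ is infinite.
\item[(ii)] The group $\cG$ has a continuum of maximal subgroups that act
minimally, contain a nontrivial local subgroup, and preserve no nontrivial
clopen partition.
\item[(iii)] If $\La$ has infinite rank, then no stabilizer of a clopen set
or of a clopen partition is maximal in $\cG$.
\end{itemize}
Thus $\cG$ does not have Property E, and each of Theorems 1.3, 1.4, 1.5 and
1.6 of \cite{GV} becomes false when that assumption is dropped.
\end{theorem}

The example also bears on groupoid homology. Matui's AH conjecture
\cite{M16} asserts that every minimal, essentially principal \'etale groupoid
$\fG$ with Cantor unit space has an exact sequence
\[
H_0(\fG)\otimes\bZ/2\bZ\longrightarrow\F(\fG)_{\mathrm{ab}}
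\stackrel{I}{\longrightarrow}H_1(\fG)\longrightarrow0,
\]
where $\F(\fG)$ is the topological full group and $I$ is the index map. Li
\cite[Corollary E]{Li} proved this for minimal groupoids with comparison.
Comparison has since been established for minimal Cantor actions of amenable
groups \cite{GL} and for minimal amenable ample groupoids \cite{ET,LMW}.

\begin{theorem}\label{main4}
There is a minimal, principal, second countable, Hausdorff \'etale groupoid
$\fG$ with Cantor unit space such that $H_1(\fG)\cong\bZ^2$ and the index map
is zero. In particular, the AH conjecture is false.
\end{theorem}

By Li's theorem, it follows that the free group of rank two has a free
minimal Cantor action without comparison. The closest earlier examples are
the nonminimal actions of Ara and Exel \cite{AE} and the topologically free
minimal actions of the free group of infinite rank found by Boldrini and
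Prasad \cite{BP} using refinement monoids.

If an action of $\La$ has a fixed point at which different elements have
different germs, then taking germs gives a retraction $\F(\La)\to\La$. In our
minimal action, the fixed point is replaced by the values of certain games on
the Cayley tree. These games, and the way their strategies are combined, come
from Marks' determinacy method \cite{Marks}. We make the action free by
labeling the tree with vertices of a finite graph, as in the work of Brandt,
Chang, Greb\'ik, Grunau, Rozho\v{n} and Vidny\'anszky \cite{BCG}. The proof of
Proposition \ref{closed-flows} is a form of round elimination \cite{BFH}. What
we add is a minimal action on which such games can be played, and the
observation that their values assemble into a group homomorphism.

Our last result concerns a minimal homeomorphism $f$ of a Cantor set.
Conjecture 1.8 of \cite{GV} states that a maximal subgroup of
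$\F(\langle f\rangle)$ stabilizes a nontrivial closed set, or stabilizes a
nontrivial partition into closed sets, or contains the commutator subgroup.

\begin{theorem}\label{main5}
Let $f$ be a homeomorphism of a Cantor set and $p$ a prime such that $f^p$ is
minimal. Then $\langle f\rangle\F(\langle f^p\rangle)$ is a maximal subgroup
of $\F(\langle f\rangle)$ that has none of these three properties.
\end{theorem}

So the conjecture fails, for instance, for the dyadic odometer and for all
Sturmian subshifts. Related maximal subgroups were constructed by Belk,
Bleak, Quick and Skipper \cite{BBQS} in Thompson's group $V$, and by Matui
\cite{M26a} from semidirect products of groupoids with $\bZ/p\bZ$. Ours is a
nonsplit analogue of Matui's subgroups. We do not decide the conjecture for
those $f$ that have a cyclic factor of every prime order, and we do not
classify the maximal subgroups that act minimally and contain no $\sA_U$.

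Sections \ref{sect-perm} and \ref{sect-max} prove Theorem \ref{main1}. They
follow the scheme of \cite[Sections 6 and 8]{GV}, with $\sA_U$ in place of
$\cG_U$. Section \ref{sect-tilings} constructs the action of the free group,
Section \ref{sect-games} introduces the games, and Section
\ref{sect-retraction} proves Theorem \ref{main2}. Theorems \ref{main3} and
\ref{main4} are derived in Section \ref{sect-E}. Section \ref{sect-cms}
contains the proof of Theorem \ref{main5}.

\section{Generalized permutations}\label{sect-perm}

In this section and the next, $\cG$ is an ample group acting minimally on a
Cantor set $X$. Every orbit then has infinitely many points in every nonempty
open set.

\begin{definition}
Let $V$ be a clopen set and let $g_1,\dots,g_m\in\cG$ be such that the sets
$g_i(V)$ are disjoint. A permutation $\pi$ of $\{1,\dots,m\}$ determines the
element of $\cG$ that sends $g_i(x)$ to $g_{\pi(i)}(x)$ for $x\in V$ and fixes
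all other points. It is called a \textbf{generalized permutation} with base
$V$, and a \textbf{generalized $k$-cycle} if $\pi$ is a $k$-cycle. The
generalized $2$-cycle that exchanges $V$ and $g(V)$ by means of $g$ is denoted
$\delta_{V;g}$.
\end{definition}

The dependence on $\pi$ is a homomorphism. Cutting the base into clopen
pieces writes a generalized $k$-cycle as a product of generalized $k$-cycles
with arbitrarily small bases. If the points $g_1(x),\dots,g_m(x)$ are
distinct, then every clopen subset of a small enough neighborhood of $x$ can
serve as a base. Note also that $g\sA_Ug^{-1}=\sA_{g(U)}$ for $g\in\cG$, and
that $\sA=\sA_X\subset\sS$.

\begin{lemma}\label{alt}
Let $U$, $U_1$, $U_2$ be nonempty clopen sets.
\begin{itemize}
\item[(i)] The group $\sA_U$ acts minimally on $U$.
\item[(ii)] If $U_1\cap U_2\ne\emptyset$, then $\sA_{U_1\cup U_2}$ is
generated by $\sA_{U_1}$ and $\sA_{U_2}$.
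\item[(iii)] $\sS=\sA\,(\sS\cap\cG_U)$.
\end{itemize}
\end{lemma}

\begin{proof}
Any three points of $U$ in one $\cG$-orbit are cyclically permuted by a
generalized $3$-cycle supported in $U$. This gives (i).

For (ii), consider a generalized $3$-cycle on sets $g_1(V),g_2(V),g_3(V)$
contained in $U_1\cup U_2$. For each $x\in V$ there are two further points
$g_4(x),g_5(x)$ in $U_1\cap U_2$. By compactness, after cutting $V$ we may
assume that $g_1(V),\dots,g_5(V)$ are disjoint, that each of the first three
lies in $U_1$ or in $U_2$, and that the last two lie in $U_1\cap U_2$. The
cycles $(i\,4\,5)$, $i=1,2,3$, generate the alternating group of degree $5$.
Each of them yields an element of $\sA_{U_1}$ or of $\sA_{U_2}$.

For (iii), take a generalized $2$-cycle on $g_1(V),g_2(V)$. After cutting $V$,
we may add two further disjoint sets $g_3(V),g_4(V)\subset U$. The permutation
$(1\,2)(3\,4)$ yields an element of $\sA$, and $(3\,4)$ yields an element of
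$\sS\cap\cG_U$.
\end{proof}

\begin{proposition}\label{partition}
Suppose a subgroup $L\subset\cG$ acts minimally and contains $\sA_U$ for some
nonempty clopen set $U$. Then $L$ preserves a clopen partition $\cQ$, permutes
its blocks transitively, and contains $\sA_V$ exactly when the clopen set $V$
lies in one block.
\end{proposition}

\begin{proof}
Let $\cL$ be the family of nonempty clopen sets $V$ with $\sA_V\subset L$. It
is $L$-invariant, so it covers $X$ by minimality. By Lemma \ref{alt}(ii), the
union of two intersecting members of $\cL$ is again a member. Let
$\cQ\subset\cL$ be a finite cover with the fewest members. Then $\cQ$ is a
partition. No member of $\cL$ meets two of its blocks, since otherwise we
could merge them. Hence the blocks are exactly the maximal members of $\cL$,
and $L$ permutes them. Transitivity follows from minimality.
\end{proof}

\section{Maximal subgroups}\label{sect-max}

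Fix a group $\Gamma$ with $\sA\subset\Gamma\subset\cG$.

\begin{lemma}\label{which-local}
Let $V$ be a nonempty clopen set. The group $\sA_V$ preserves a closed nowhere
dense set $Y$ if and only if $V\cap Y=\emptyset$. It preserves a clopen
partition if and only if $V$ lies in one block.
\end{lemma}

\begin{proof}
Both conditions are clearly sufficient. If $V$ meets $Y$, then $\sA_V$ moves a
point of $Y$ out of $Y$, by Lemma \ref{alt}(i). If $V$ meets two blocks, then
a generalized $3$-cycle in $V$ with a small base moves a point of the first
block into the second while fixing another point of the first.
\end{proof}

Thus a standard stabilizer does not contain $\sA$, and the stabilizer of a
closed nowhere dense set or of a clopen partition determines that set or
partition.

\begin{lemma}\label{overgroups}
If $K$ is a standard stabilizer in $\Gamma$ and $K\subsetneq L\subset\Gamma$
for a group $L$, then $L\supset\sA$.
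\end{lemma}

\begin{proof}
In each case we show that $L$ acts minimally and that the partition $\cQ$ from
Proposition \ref{partition} is $\{X\}$.

(a) The group $K$ contains $\sA_V$ for all clopen $V\subset X\setminus Y$. By
Lemma \ref{alt}(i), a closed $K$-invariant set that meets $X\setminus Y$
contains $X\setminus Y$, and so equals $X$. The only other nonempty closed
$K$-invariant set is $Y$, which $L$ does not preserve. Hence $L$ acts
minimally. Some clopen subset of $X\setminus Y$ meets every block of $\cQ$.
It lies in one block, so $\cQ=\{X\}$.

(b), (c) The group $K$ contains $\sA_U$ for each $U\in\cP$, so closed
$L$-invariant sets are unions of blocks. In case (b), $L$ preserves neither
block, because $L\ne K$. In case (c), already $K$ is transitive on the
blocks. Hence $L$ acts minimally. The partition $\cQ$ is coarser than $\cP$,
and strictly so because $L\ne K$. This settles (b). In case (c) the blocks of
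$\cP$ are images of one another under $\cG$. Therefore every $3$-cycle of
blocks is induced by an element of $\sA\cap K$. Alternating groups of degree
at least $3$ are primitive, so $\cQ=\{X\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Condition (i) implies maximality by Lemmas \ref{which-local} and
\ref{overgroups}. For $H\supset\sA$, maximality is equivalent to (ii). So let
$H$ be maximal with $H\not\supset\sA$. Then $H\sA=\Gamma$, and we must show
that $H$ is a standard stabilizer.

If $H$ does not act minimally, take a minimal nonempty closed invariant set
$Y\ne X$. Since $\sA$ does not preserve $Y$, maximality gives
$H=\St_\Gamma(Y)$. The boundary of $Y$ is invariant, so $Y$ is nowhere dense
or clopen. In the first case $H$ has the form (a). In the second, $H$ lies in
the proper subgroup $\St_\Gamma(\{Y,X\setminus Y\})$ and so equals it. If $H$
acts minimally, then it preserves the partition $\cQ$ from Proposition
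\ref{partition}, which is nontrivial because $H\not\supset\sA$. Hence
$H=\St_\Gamma(\cQ)$ has the form (b) or (c).

Finally, every standard stabilizer $K$ contains $\Gamma\cap\cG_U$ for some
nonempty clopen set $U$. If $\Gamma\subset\sS$, Lemma \ref{alt}(iii) gives
$\Gamma=\sA(\Gamma\cap\cG_U)=K\sA$.
\end{proof}

\begin{remark}\label{recover}
Suppose $\cG$ has Property E, and let $U$ be a nonempty clopen set. The proof
of Proposition \ref{partition} then works with local subgroups in place of the
groups $\sA_V$. Apply it to $L=\sA\cG_U$, which preserves no nontrivial clopen
partition. We get $\sA\cG_U=\cG$, and hence $\Gamma=\sA(\Gamma\cap\cG_U)$ for
every $\Gamma$. In this way Theorem \ref{main1} contains the maximality
results of \cite{GV} and \cite{M26b} that rest on Property E.
\end{remark}

\section{Tilings}\label{sect-tilings}

Let $\La$ be a countable free group with basis $B$, and let $a,b\in B$ be
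distinct. We regard $\La$ as a tree with an oriented \emph{$s$-edge} $v\to sv$
for each $v\in\La$ and $s\in B$. Right translations are automorphisms of this
tree. The group acts on functions defined on $\La$ by $(\ga x)(v)=x(v\ga)$.

\begin{definition}
Let $T\subset\La$ be a finite subtree. A \textbf{$T$-tiling} is a partition of
$\La$ into \textbf{tiles} $Tv$. We identify it with the function
$\tau:\La\to T$ that gives the \textbf{position} of a vertex in its tile:
$\tau(tv)=t$ for each tile $Tv$ and each $t\in T$.
\end{definition}

Let $e_s(T)$ be the number of $s$-edges in $T$. Then
\begin{equation}\label{euler}
\sum_{s\in B}e_s(T)=|T|-1.
\end{equation}
Exactly $|T|-e_s(T)\ge1$ of the $s$-edges leave $T$, and the same number enter
$T$. Hence a translate of any finite subtree can be attached to a given
subtree along any edge that has just one endpoint in the latter. The
translate lies in the half-tree beyond that edge, so attachments along
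different edges do not interfere. In particular, a finite connected union of
disjoint tiles extends to a tiling, and finitely many such unions have
disjoint translates whose union is connected.

Enumerate the nontrivial elements of $\La$ as $\ga_1,\ga_2,\dots$. The
\emph{$j$-neighbors} of $v$ are $\ga_jv$ and $\ga_j^{-1}v$. A (partial)
\emph{$j$-coloring} is a (partial) map $\La\to\{1,2,3\}$ that never gives the
same color to a vertex and its $j$-neighbor. Every partial $j$-coloring
extends to all of $\La$, one vertex at a time. Choose finite subtrees
$\{1,a,b\}\subset W_1\subset W_2\subset\cdots$ with union $\La$.

We shall construct finite subtrees $T_n$, each equipped with a partial
$j$-coloring for every $j\le n$, such that both $j$-neighbors of each vertex
colored by the $j$-th coloring lie in $T_n$. Given these data, let $X_n$ be
the space of tuples $(\tau,\kappa_1,\dots,\kappa_n)$, where $\tau$ is a
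$T_n$-tiling and $\kappa_j$ is a $j$-coloring of $\La$ that extends, on every
tile, the translate of the partial $j$-coloring of $T_n$. Colors prescribed in
different tiles cannot conflict. So every tiling occurs, and $X_n$ is a
nonempty subshift over a finite alphabet. An \emph{$n$-pattern} is the
restriction of a point of $X_n$ to $W_n$.

Start with $T_1=\{1,a,a^2\}$ and the empty coloring. Suppose $T_n$ is
constructed. For each of the finitely many $n$-patterns $P$, choose
$x_P\in X_n$ extending $P$. Choose also a finite connected union $R_P$ of tiles
of $x_P$ that contains $W_n$ and all $j$-neighbors of its vertices for
$j\le n$. Form a subtree out of disjoint translates $R_Pv_P$. Call a tile in
$R_Pv_P$ \emph{auxiliary} if it does not contain $v_P$. Now attach further
$T_n$-tiles until the proportion of auxiliary ones is at most $2^{-n-1}$. The
result is $T_{n+1}$. Auxiliary tiles do exist, because in some patterns $1$
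and $b$ lie in different tiles.

For $j\le n$, the partial $j$-coloring of $T_{n+1}$ consists of the colors
prescribed on its $T_n$-tiles and of the colors of each pattern $P$,
translated to $W_nv_P$. Inside $R_Pv_P$ all these colors come from $x_P$. The
$j$-neighbors of a colored vertex lie in the same set $R_Pv_P$ or in the same
added tile. So this is a partial $j$-coloring of the required kind. For
$j=n+1$ we take the empty coloring.

Subdividing the tiles and forgetting $\kappa_{n+1}$ gives a continuous
equivariant map $X_{n+1}\to X_n$. Let $X$ be the inverse limit. It is
nonempty, compact, metrizable and totally disconnected.

\begin{definition}
For $t\in T_n$, the \textbf{$n$-cell} $C_n(t)$ is the set of $x\in X$ in whose
$T_n$-tiling the vertex $1$ has position $t$. If $E$ is a union of $k$
distinct $n$-cells, its \textbf{density} is $d(E)=k/|T_n|$.
\end{definition}

The $n$-cells form a clopen partition of $X$. The density does not change when
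we regard $E$ as a union of $(n+1)$-cells. If $t,\ga t\in T_n$, then
$\ga C_n(t)=C_n(\ga t)$. Let $N_n(x)$ be the set of points of $X$ whose image
in $X_n$ has the same $n$-pattern as that of $x$. These sets form a decreasing
neighborhood base at $x$. By construction,
\begin{equation}\label{planted}
C_{n+1}(v_P)\subset N_n(x)\quad\text{if $P$ is the $n$-pattern of $x$.}
\end{equation}

\begin{lemma}
The action of $\La$ on $X$ is free and minimal, and $X$ is a Cantor set.
\end{lemma}

\begin{proof}
Since $\kappa_j(\ga_j)\ne\kappa_j(1)$, the element $\ga_j$ has no fixed point.
Every orbit meets every cell, and by \eqref{planted} every nonempty open set
contains a cell. So the action is minimal. Being infinite and minimal, $X$ has
no isolated points.
\end{proof}

The ratio $e_s(T_n)/|T_n|$ does not decrease with $n$. Denote its limit by
$\theta_s$. Some $T_1$-tiles in $T_2$ are joined by an $a$-edge, and some by a
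$b$-edge. Together with \eqref{euler}, this gives
\begin{equation}\label{frequencies}
\sum_{s\in B}\theta_s\le1,\qquad \frac23<\theta_a<1,\qquad
\theta_s<\frac13\quad\text{for }s\ne a.
\end{equation}

\section{Flows and games}\label{sect-games}

Each orbit in $X$ is a tree with edges $x\to sx$, $s\in B$.

\begin{definition}
A \textbf{flow} is a family $\xi=(\xi_s)_{s\in B}$ of functions in $C(X,\bZ)$,
all but finitely many of which are zero. We think of $\xi_s(x)$ as the amount
carried by the edge $x\to sx$. The flow is \textbf{closed} if
$\sum_s\bigl(\xi_s(x)-\xi_s(s^{-1}x)\bigr)=0$ for all $x$.
\end{definition}

This section is devoted to the following two statements.

\begin{proposition}\label{closed-flows}
All components of a closed flow are constant functions.
\end{proposition}

\begin{proposition}\label{values}
There are order-preserving maps $\nu_s:C(X,\bZ)\to\bZ$, $s\in B$, with
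$\nu_s(0)=0$ and $\nu_s(u+k)=\nu_s(u)+k$ for $k\in\bZ$, that have the
following property. Let $E$ be a possibly empty union of $m$-cells, for some
$m$. Let $\xi,\eta$ be flows such that $\xi_s\le\eta_s$ for all $s$ and
\begin{equation}\label{capacity}
\sum_{s\in B}\bigl(\eta_s(x)-\xi_s(s^{-1}x)\bigr)\le1-\chi_E(x)
\quad\text{for all }x\in X.
\end{equation}
Then $\nu_s(\eta_s)\ne\nu_s(\xi_s)$ for at most one $s$, and such an $s$
satisfies $\theta_s\ge d(E)$.
\end{proposition}

Both are proved on auxiliary spaces $\Om_n$, in which the two sides of an edge
between tiles can be chosen almost independently. Choose increasing finite
sets $B_n$ with union $B$. For a fixed $n$, put
\[
\varepsilon=\frac1{2|B_n||T_n|},\qquad
\beta=\frac1{1+\max_{j\le n}|\ga_j|},
\]
where $|\cdot|$ on $\La$ is the word length. As $\La$ is residually finite, it
has a finite quotient $Q$ in which $\ga_1,\dots,\ga_n$ are nontrivial. Give
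$\Sigma=Q^M$ the uniform probability measure and the normalized Hamming
distance $\rho$. By concentration of measure \cite{McD}, we can fix
$M\ge1/\beta$ so large that
\begin{equation}\label{concentration}
\text{any two subsets of $\Sigma$ of measure $\ge\varepsilon$ are at distance
$\le\beta$.}
\end{equation}
The group $\La$ acts on $\Sigma$ isometrically, by left multiplication in all
coordinates. Each $\ga_j$ with $j\le n$ moves every point by distance $1$.

A pair $(\si,\si')\in\Sigma^2$ is \emph{$s$-admissible} if
$\rho(s\si,\si')\le\beta$. A \emph{labeling} is a map $\lambda:\La\to\Sigma$
such that $(\lambda(v),\lambda(sv))$ is $s$-admissible for all $v\in\La$ and
$s\in B$. Since $(\si,s\si)$ is always $s$-admissible, a labeling of any
subtree extends to $\La$. Let $\Om_n$ be the compact $\La$-space of pairs
consisting of a $T_n$-tiling and a labeling.

\begin{lemma}
There is a continuous equivariant map $\Om_n\to X_n$ that keeps the tiling
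unchanged.
\end{lemma}

\begin{proof}
For $j\le n$ we have
$\rho(\ga_j\lambda(v),\lambda(\ga_jv))\le|\ga_j|\beta<1$. So $j$-neighbors have
different labels. To define $\kappa_j$, start with the colors prescribed by
the tiling and go through the elements of $\Sigma$ in a fixed order. Give each
uncolored vertex with the current label the least color not yet carried by its
$j$-neighbors. The color of a vertex depends only on a bounded neighborhood of
it.
\end{proof}

Every $u\in C(X,\bZ)$ is the pullback of a continuous function on some $X_m$.
We fix such a function, and write $u$ also for its pullback to $\Om_n$,
$n\ge m$. We use the following \emph{transfer principle}. If a pointwise
relation among finitely many functions and their translates holds on $X$,
then it holds on $\Om_n$ for all large $n$. Indeed, the subsets of $X_n$ where
it fails are compact, map into one another, and have empty inverse limit.

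An edge that joins two different tiles is a \emph{border edge}. Removing it
splits the tree into two \emph{halves}. The \emph{first layer} of a half is its
tile at that edge. Its \emph{$i$-th layer} consists of its tiles at distance
$i-1$ from the first one, distance being measured in the tree of tiles. Layers
are always taken together with their labels. Two tiled and labeled halves can
be joined along an $s$-edge whenever the labels at the ends of that edge form
an $s$-admissible pair.

\begin{proof}[Proof of Proposition \ref{closed-flows}]
Let $\zeta$ be a closed flow, and take $n$ large enough for it to be closed on
$\Om_n$. A point $\om\in\Om_n$ assigns the amount $\zeta_s(v\om)$ to the edge
$v\to sv$. The net outflow from every vertex, and hence from every tile, is
zero. By continuity there is $r\ge1$ such that, for every $s$, the amount on a
border $s$-edge depends only on the first $r$ layers of its two halves.

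Let $e$ be a border edge and $R$ either of the tiles it joins. The amount on
$e$ is determined by the amounts on the other border edges of $R$. These
depend on the half beyond $e$ only through its first $r-1$ layers. So the
amount on $e$ does not change if we alter either half while keeping its first
$r-1$ layers. If $r\ge2$, we can alter one half and then the other, as the
labels at the ends of $e$ are kept. Thus $r$ can be replaced by $r-1$.

We arrive at $r=1$, where the same argument shows that either half can be
replaced by any half compatible with the other. So the amount on a border
$s$-edge depends only on the $s$-admissible pair at its ends, and it does not
change when one member of the pair is changed. Since $\beta\ge1/M$, such
changes connect all $s$-admissible pairs. Hence all border $s$-edges carry the
same amount $k_s$. The flow $(\zeta_s-k_s)_s$ is closed and vanishes on border
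edges. It vanishes inside the tiles too, because they are finite trees.

Thus $\zeta_s$ is constant on $\Om_n$ for all large $n$. If it took two values
on $X$, it would take them on two cells. By the transfer principle it would
then take both on $\Om_n$.
\end{proof}

We now define the games. Fix $u\in C(\Om_n,\bZ)$, $s\in B$, and an
$s$-admissible pair $(\si,\si')$. Two players build a point $\om\in\Om_n$ in
which $1\to s$ is a border edge whose ends are labeled $\si$ and $\si'$. Player
Min builds the half containing $1$, and player Max builds the half containing
$s$. They take turns, Min first, each adding the next layer of his own half. A
legal move always exists. Max wants $u(\om)$ to be large and Min wants it to be
small. The function $u$ takes finitely many values and is determined by a
bounded number of rounds. So backward induction gives a value
$\val(\si,\si')$ and optimal strategies for both players. Put
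\[
u^+(\si)=\max_{\si'}\val(\si,\si'),\qquad
u^-(\si')=\min_{\si}\val(\si,\si'),
\]
where only $s$-admissible pairs are considered.

\begin{definition}
We let $\nu_{n,s}(u)$ be the least integer $k$ such that the set
$\{u^+\le k\}\subset\Sigma$ has measure at least $\varepsilon$.
\end{definition}

The map $\nu_{n,s}$ preserves order, vanishes at $0$, and commutes with adding
constants. For $k=\nu_{n,s}(u)$,
\begin{equation}\label{typical}
\text{both $\{u^+<k\}$ and $\{u^->k\}$ have measure less than $\varepsilon$.}
\end{equation}
For the first set this is the definition. If it failed for the second, we
could apply \eqref{concentration} to the sets $s\{u^+\le k\}$ and $\{u^->k\}$.
This would give an $s$-admissible pair with
$k<u^-(\si')\le\val(\si,\si')\le u^+(\si)\le k$, which is absurd.

\begin{lemma}\label{combine}
Let $\xi_s,\eta_s\in C(\Om_n,\bZ)$ for $s\in B_n$. There is $\om\in\Om_n$
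having $T_n$ itself as a tile such that, for all $s\in B_n$ and $t\in T_n$,
\begin{align*}
\eta_s(t\om)&\ge\nu_{n,s}(\eta_s)&&\text{if }st\notin T_n,\\
\xi_s(s^{-1}t\om)&\le\nu_{n,s}(\xi_s)&&\text{if }s^{-1}t\notin T_n.
\end{align*}
\end{lemma}

\begin{proof}
Label $T_n$ by $t\mapsto t\si$, where $\si\in\Sigma$ is chosen so that
\[
\eta_s^+(t\si)\ge\nu_{n,s}(\eta_s),\qquad
\xi_s^-(t\si)\le\nu_{n,s}(\xi_s)
\qquad(s\in B_n,\ t\in T_n).
\]
This is possible because, by \eqref{typical}, each of these $1/\varepsilon$
conditions excludes a set of measure less than $\varepsilon$.

For each edge $t\to st$ that leaves $T_n$ with $s\in B_n$, give $st$ a label
attaining the maximum in $\eta_s^+(t\si)$. Translate the game for $\eta_s$ to
this edge, and let the half beyond the edge be built by an optimal strategy of
Max. For each edge $s^{-1}t\to t$ that enters $T_n$ with $s\in B_n$, give
$s^{-1}t$ a label attaining the minimum in $\xi_s^-(t\si)$. Let the half beyond
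it be built by an optimal strategy of Min in the game for $\xi_s$. Fill the
halves beyond the remaining border edges of $T_n$ arbitrarily.

All these games can be played at once. At stage $i\ge1$ we add the tiles at
distance $i$ from $T_n$. Those beyond a border edge $e$ of $T_n$ form the
$i$-th layer of its outer half. To choose them, the strategy at $e$ needs to
know at most the first $i$ layers of the inner half, which are the opponent's
moves. These layers lie within distance $i-1$ of $T_n$, so they are already
built. The resulting point $\om$ is, at each such edge, the outcome of a play
in which the outer player acted optimally. This gives the required
inequalities.
\end{proof}

\begin{proof}[Proof of Proposition \ref{values}]
For $u\in C(X,\bZ)$, the integers $\nu_{n,s}(u)$ are defined and bounded for
large $n$. Let $\nu_s(u)$ be their limit along a fixed nonprincipal
ultrafilter. By the transfer principle, $\nu_s$ is well defined, preserves
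order, vanishes at $0$, and commutes with adding constants.

Let $\xi,\eta,E$ be as in the statement. Choose $n\ge m$ such that $B_n$
contains all $s$ for which $\xi_s$ or $\eta_s$ is nonzero, the hypotheses hold
on $\Om_n$, and $\nu_{n,s}$ agrees with $\nu_s$ on $\xi_s$ and $\eta_s$ for all
$s$. Take $\om$ from Lemma \ref{combine}, and sum \eqref{capacity} over the
points $t\om$, $t\in T_n$. The right-hand sides add up to $(1-d(E))|T_n|$. On
the left, an edge $t\to st$ inside $T_n$ contributes
$\eta_s(t\om)-\xi_s(t\om)\ge0$. The terms for the edges leaving and entering
$T_n$ are estimated by Lemma \ref{combine}. We obtain
\[
\sum_s\bigl(|T_n|-e_s(T_n)\bigr)\bigl(\nu_s(\eta_s)-\nu_s(\xi_s)\bigr)
\le\bigl(1-d(E)\bigr)|T_n|.
\]
The differences $\nu_s(\eta_s)-\nu_s(\xi_s)$ are nonnegative integers. If two
of them were nonzero, the left side would be at least $|T_n|+1$ by
\eqref{euler}. If the one for $s$ is nonzero, then $e_s(T_n)\ge d(E)|T_n|$, and
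so $\theta_s\ge d(E)$.
\end{proof}

\section{The retraction}\label{sect-retraction}

Let $\cG=\F(\La)$. As the action is free, each $g\in\cG$ has a unique
continuous map $c_g:X\to\La$ with $g(x)=c_g(x)x$. To define $\phi(g)$, we
deform the constant map $1$ into $c_g$ and record the jumps of the values
$\nu_s$ along the way.

\begin{definition}
A \textbf{configuration} is a continuous map $c:X\to\La$. We picture it as
placing the particle that starts at $x$ at the point $c(x)x$. Let $s\in B$,
and let $V$ be a clopen set on which $c$ is constant. The \textbf{$s$-move} on
$V$ replaces $c$ by the configuration equal to $sc$ on $V$ and to $c$
elsewhere.
\end{definition}

Write $cV$ for the clopen set $\{c(x)x\mid x\in V\}$. Let $\xi^c$ be the flow
in which each particle carries one unit along the geodesic from $x$ to $c(x)x$.
An $s$-move on $V$ adds $\chi_{cV}$ to $\xi^c_s$ and does not affect the other
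components. The number of particles at a point $y$ is
\begin{equation}\label{load}
\ell_c(y)=1+\sum_s\bigl(\xi^c_s(s^{-1}y)-\xi^c_s(y)\bigr).
\end{equation}

\begin{lemma}\label{Phi}
There is a map $\Phi$ from configurations to $\La$ such that $\Phi(1)=1$ and,
for every $s$-move from $c$ to $c'$,
\[
\Phi(c')=s^{\,\nu_s(\xi^{c'}_s)-\nu_s(\xi^c_s)}\,\Phi(c).
\]
\end{lemma}

\begin{proof}
Call the power of $s$ in this formula the \emph{weight} of the move. For a
clopen partition $\cP$, the configurations constant on its blocks are the
vertices of the product of trees $\La^{\cP}$. Its edges are the moves on single
blocks. A product of trees is simply connected. So to define $\Phi$ on
$\La^{\cP}$, it suffices to check that the two directed paths around each
square have the same product of weights.

A square is spanned by an $s$-move on $V$ and an $s'$-move on $V'$, both
starting from a configuration $c$, where $V$ and $V'$ are distinct blocks. If
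$s=s'$, the exponents along either path add up to the total change of $\nu_s$.
Suppose $s\ne s'$. Then opposite sides have equal weights, since the weight of
a move depends only on the corresponding component of the flow. Let
$\xi=\xi^c$, and let $\eta$ be the flow at the opposite corner. By
\eqref{load},
\[
\sum_{r\in B}\bigl(\eta_r(y)-\xi_r(r^{-1}y)\bigr)
=1-\ell_c(y)+\chi_{cV}(y)+\chi_{cV'}(y)\le1,
\]
because the particles from $V$ and those from $V'$ are distinct. By
Proposition \ref{values} with $E=\emptyset$, one of the two weights is trivial.
Hence they commute.

When $\cP$ is refined, an $s$-move becomes a sequence of $s$-moves whose
exponents have the same sum. So the definitions for different partitions
agree.
\end{proof}

\begin{proposition}\label{retraction}
The map $\phi(g)=\Phi(c_g)$ is a homomorphism $\cG\to\La$ that restricts to
the identity on $\La$. It has the following properties.
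\begin{itemize}
\item[(i)] For $g\in\cG$, the function $\xi^{c_g}_s$ is constant and equals
the exponent sum of $s$ in $\phi(g)$.
\item[(ii)] If $g$ fixes pointwise a union $E$ of $m$-cells, then $\phi(g)$
lies in the subgroup generated by $\{s\in B\mid\theta_s\ge d(E)\}$.
\end{itemize}
\end{proposition}

\begin{proof}
For $h\in\cG$ we have $\ell_{c_h}=1$. So $\xi^{c_h}$ is closed, and it is
constant by Proposition \ref{closed-flows}. The exponent sum of $s$ in
$\Phi(c)$ is $\nu_s(\xi^c_s)$, which proves (i).

For a configuration $c$, put $(c*h)(x)=c(h(x))c_h(x)$. Then $1*h=c_h$ and
$c_g*h=c_{gh}$. Since orbits are trees and $h$ is a bijection,
$\xi^{c*h}=\xi^c+\xi^{c_h}$. The operation $*h$ turns an $s$-move on $V$ into a
sequence of $s$-moves on pieces of $h^{-1}(V)$. Their total weight is the
weight of the original move, because $\xi^{c_h}$ is constant and $\nu_s$
commutes with adding constants. Following a path from $1$ to $c$, we get
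$\Phi(c*h)=\Phi(c)\Phi(c_h)$. Thus $\phi$ is a homomorphism. For $s\in B$, the
configuration $c_s$ is obtained from $1$ by the $s$-move on $X$, whose weight
is $s$. Hence $\phi(s)=s$.

In (ii) we have $c_g=1$ on $E$. So $c_g$ is joined to $1$ by moves, and
inverses of moves, on sets disjoint from $E$. Consider such an $s$-move, from
$c$ to $c'$ on $V$. The particles from $E$ have not moved, so
$\ell_c\ge\chi_E+\chi_{cV}$. By \eqref{load}, the flows $\xi=\xi^c$ and
$\eta=\xi^{c'}$ satisfy \eqref{capacity}. By Proposition \ref{values}, the
weight of the move is trivial unless $\theta_s\ge d(E)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Since $\La$ is torsion-free, $\phi$ is trivial on elements of finite order, and
hence on $\sS$. By \eqref{frequencies}, for large $n$ we have
$1-1/|T_n|>\theta_s$ for all $s$. If $U$ is an $n$-cell, then Proposition
\ref{retraction}(ii) with $E=X\setminus U$ gives $\phi(\cG_U)=\{1\}$.
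\end{proof}

\section{Failure of Property E}\label{sect-E}

We keep the notation of the last three sections. First we treat nowhere dense
sets.

\begin{lemma}\label{fat-set}
There is an infinite, closed, nowhere dense set $Y\subset X$ such that
$\St_\cG(Y)$ acts minimally on $Y$ and
$\phi(\St_\cG(Y))\subset\langle a\rangle$.
\end{lemma}

\begin{proof}
Let $Y_1=X$. Let $Y_{n+1}$ be the set of $x\in Y_n$ for which the $T_n$-tile
containing $1$ is not auxiliary in its $T_{n+1}$-tile. Then $Y_n$ is a union of
$n$-cells, and $d(Y_n)\ge1-\sum_{i\ge1}2^{-i-1}=1/2$. Put $Y=\bigcap_nY_n$.

Each $T_{n+1}$ contains both auxiliary and nonauxiliary tiles. So every
$n$-cell in $Y_n$ meets $Y$, and every $n$-cell contains an $(n+1)$-cell
disjoint from $Y$. Hence $Y$ is infinite and nowhere dense.

If $C_n(t)$ and $C_n(t')$ are distinct cells in $Y_n$, then the generalized
$2$-cycle that exchanges them by means of $t't^{-1}$ preserves $Y$. Indeed, it
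only changes the position of the vertex $1$ within its $T_n$-tile. Let $y\in Y$
have $n$-pattern $P$. The cell $C_{n+1}(v_P)$ lies in $N_n(y)$ by
\eqref{planted}. It lies in $Y_{n+1}$, since $N_n(y)\subset Y_n$ and the tile
containing $v_P$ is not auxiliary. So every orbit of $\St_\cG(Y)$ in $Y$ meets
$N_n(y)$. This proves minimality.

Now let $g\in\St_\cG(Y)$, $y\in Y$ and $\ga=c_g(y)$. Take $n$ so large that
$\ga\in W_n$ and $c_g=\ga$ on $N_n(y)$, and let $P$ be the $n$-pattern of $y$.
Suppose that $1$ and $\ga$ lie in different $T_n$-tiles of $y$. Then $\ga v_P$
lies in an auxiliary tile of $T_{n+1}$. So $g$ maps the cell $C_{n+1}(v_P)$,
which meets $Y$, onto the cell $C_{n+1}(\ga v_P)$, which does not. This is
impossible. Hence, for all $x\in N_n(y)$, the vertices $1$ and $c_g(x)$ lie in
one $T_n$-tile of $x$, and so in one $T_m$-tile for every $m\ge n$. By
compactness there is $m$ such that $1$ and $c_g(x)$ lie in one $T_m$-tile of
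$x$ for all $x\in Y_m$.

The $T_m$-tiles cut each orbit into finite sets, each having one point in every
$m$-cell. If $R$ is such a set, then $g$ maps $R\cap Y_m$ injectively into $R$.
Extend this injection to a permutation of $R$ by matching the remaining points
in increasing order, with respect to a fixed ordering of the $m$-cells. These
permutations define an element $h\in\cG$ of finite order that agrees with $g$
on $Y_m$. Then $\phi(g)=\phi(h^{-1}g)$. This element lies in $\langle a\rangle$
by Proposition \ref{retraction}(ii) and \eqref{frequencies}, since $h^{-1}g$
fixes $Y_m$ pointwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
If a subgroup $K\subset\cG$ does not contain $\sA$ and $\phi(K)\ne\La$, then
$K\subsetneq K\sA\subsetneq\cG$, so $K$ is not maximal. Together with Lemma
\ref{fat-set}, this proves (i) for the form (a).

Let $g$ preserve a clopen partition $\cP$. If $g(U)\ne U$ for a block $U$, then
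$\delta_{U;g}\,g$ also preserves $\cP$, and it leaves more blocks invariant
than $g$ does. An element that leaves all blocks invariant is a product of
elements of their local subgroups. Hence $\phi(\St_\cG(\cP))$ is generated by
the groups $\phi(\cG_U)$, $U\in\cP$.

Take for $\cP$ either the partition into the three $1$-cells, or the partition
into one $1$-cell and its complement. The three cells are permuted cyclically
by a generalized $3$-cycle, so we get standard stabilizers of the forms (c) and
(b). The complement of each block has density at least $1/3$. By Proposition
\ref{retraction}(ii) and \eqref{frequencies},
$\phi(\St_\cG(\cP))\subset\langle a\rangle$. This completes (i). By
\cite[Theorem 1.4]{GV}, it also shows that $\cG$ does not have Property E.

The free group of rank two has a continuum of maximal subgroups \cite{MS}, and
hence so does $\La$. Their preimages under $\phi$ are maximal in $\cG$, and by
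Theorem \ref{main2} they contain $\sA$ and a nontrivial local subgroup. Lemmas
\ref{alt}(i) and \ref{which-local} now give (ii).

For (iii), let $\cP$ be any nontrivial clopen partition. The complement of
each block contains a cell $E$, and by \eqref{frequencies} only finitely many
$s$ satisfy $\theta_s\ge d(E)$. So $\phi(\St_\cG(\cP))$ lies in the subgroup
generated by a finite subset of $B$, which is proper when $B$ is infinite. The
stabilizer of a nontrivial clopen set $U$ lies in
$\St_\cG(\{U,X\setminus U\})$. Thus none of these stabilizers is maximal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
Let $B=\{a,b\}$, and let $U$ be a nonempty clopen set with
$\phi(\cG_U)=\{1\}$. Let $\fG$ be the restriction of the transformation
groupoid $\La\ltimes X$ to $U$. It is minimal, principal, second countable and
Hausdorff, and its topological full group is $\cG_U$. The inclusion induces an
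isomorphism
\[
H_1(\fG)\cong H_1(\La\ltimes X)=H_1\bigl(\La,C(X,\bZ)\bigr)
\]
(see \cite[Section 3]{M12}). It is compatible with the index maps, since the
index of an element is the class of its graph.

As $\La$ is free, the last group is the group of closed flows. Under this
identification, a cycle is sent to the flow obtained by replacing each arrow
with the geodesic between its ends. In particular, the index of $g$ is
$\xi^{c_g}$. By Proposition \ref{closed-flows}, $H_1(\fG)\cong\bZ^2$. By
Proposition \ref{retraction}(i), the index of every $g\in\cG_U$ is zero.
\end{proof}

\section{Cantor minimal systems}\label{sect-cms}

Let $f$ and $p$ be as in Theorem \ref{main5}, and let
$\cG=\F(\langle f\rangle)$. Each $g\in\cG$ has the form $g(x)=f^{n_g(x)}(x)$ for
a unique continuous function $n_g:X\to\bZ$. Since $n_{gh}=n_g\circ h+n_h$, the
set
\[
H=\langle f\rangle\F(\langle f^p\rangle)
=\{g\in\cG\mid n_g\text{ is constant modulo }p\}
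\]
is a subgroup.

We use one known fact. There is a homomorphism $\cG\to\bZ$ sending $f$ to $1$
whose kernel is generated by elements of finite order (see
\cite[Section 5]{GPS} and \cite[Section 4]{M06}). For an element of finite
order, the points of each given period form a clopen set, because $f$ has no
periodic points. This set has a clopen subset that meets each cycle once. So
the element is a product of generalized cycles and belongs to $\sS$.
Consequently $\cG=\langle f\rangle\sS$.

\begin{proof}[Proof of Theorem \ref{main5}]
The group $H$ acts minimally. A generalized $3$-cycle on $V,f(V),f^2(V)$ with a
small nonempty base $V$ is a commutator that does not belong to $H$. Suppose
$H$ preserves a partition into closed sets, and a block $Z$ contains two
distinct points $x,y$. For any $y'\ne x$ in the $f^p$-orbit of $y$, some element
of $\F(\langle f^p\rangle)$ fixes $x$ and sends $y$ to $y'$. So $Z$ is dense,
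and $Z=X$. It remains to prove maximality.

Let $L$ be a subgroup of $\cG$ that properly contains $H$. Write
$x\sim f^n(x)$ if $n=0$, or if $\delta_{V;f^n}\in L$ for all clopen subsets $V$
of some neighborhood of $x$. This is an equivalence relation, transitivity
coming from the identity $(1\,3)=(1\,2)(2\,3)(1\,2)$. Conjugating generalized
$2$-cycles with small bases shows that $x\sim y$ implies $g(x)\sim g(y)$ for
all $g\in L$. Since $f\in L$, the set $\{n\mid x\sim f^n(x)\}$ is a subgroup of
$\bZ$ for each $x$. It contains $p$.

Take $g\in L\setminus H$. The orbits of $f^p$ are dense, so one of them
contains points $x,y$ with $n_g(x)\not\equiv n_g(y)\pmod p$. Then
$g(x)\sim g(y)$, and $g(y)=f^n(g(x))$ with $n$ not divisible by $p$. As $p$ is
prime, the set $\{z\mid z\sim f(z)\}$ contains $g(x)$. This set is open and
$f$-invariant, so it is all of $X$. Hence $z\sim f^n(z)$ for all $z$ and $n$.
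By compactness, every generalized $2$-cycle in $\cG$ is a product of
generalized $2$-cycles in $L$. Therefore $L\supset\langle f\rangle\sS=\cG$.
\end{proof}

\end{document}
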